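\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}
\newcommand{\cL}{\mathcal L}\newcommand{\cR}{\mathcal R}\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}\newcommand{\OK}{\mathfrak O_K}\newcommand{\Nm}{\mathrm N}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}\newcommand{\fe}{\mathfrak e}\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}\newcommand{\fD}{\mathfrak D}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\GL}{GL}
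\DeclareMathOperator{\Area}{Area}\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Disc}{Disc}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator*{\av}{av}

\title{Cusp forms and the primes represented by a cubic form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be an irreducible binary cubic form, such as $x^3+2y^3$. Heath-Brown and Moroz counted the prime values of $F$ in congruence classes. We treat non-abelian conditions. The Hecke eigenvalues of any holomorphic newform of weight at least $2$, and more generally of any tempered cusp form on $\GL_2$ over the cubic field of $F$, average to zero over the prime values of $F$.

It follows that these primes obey Chebotarev's law in extensions of dihedral type. In particular, $F$ has infinitely many prime values in common with a given binary quadratic form, provided that congruences allow it and the two discriminants lie in different square classes. The main step is to show that Hecke eigenvalues along $F$ have exponent of distribution greater than $1/3$.
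\end{abstract}

\maketitle

\section{Introduction}

\subsection{Prime values of a cubic form}
Let $F\in\Z[x,y]$ be a primitive irreducible cubic form, $\theta$ a root of $F(t,1)$, and $K=\Q(\theta)$. For non-zero $(x,y)\in\Z^2$, the ideal
\[\fn(x,y)=(x-\theta y)\,(1,\theta)^{-1}\]
is integral and has norm $|F(x,y)|$. Fix a class $v_0+M\Z^2$. For $\cR\subset\R^2$, put
\[\cP(\cR)=\{v\in\cR\cap(v_0+M\Z^2): |F(v)|\text{ is prime}\}.\]

Heath-Brown \cite{HB} proved that $x^3+2y^3$ is prime infinitely often. Heath-Brown and Moroz \cite{HBM1,HBM2} extended this as follows. Suppose that $F(1,1)>0$ and that no prime divides all values of $F$ on $v_0+M\Z^2$. Then there are $c,\sigma>0$ and squares $\cR_N$, of side $\asymp N(\log N)^{-c}$ and at distance $o(N)$ from $(N/2,N/2)$, such that
\begin{equation}\label{eq:hbm}
\#\cP(\cR_N)\sim\sigma\,\frac{\Area(\cR_N)}{\log N}.
\end{equation}

\subsection{Questions of distribution}
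By class field theory, \eqref{eq:hbm} describes how the prime values of $F$ split in abelian extensions. Only about $X^{2/3}$ integers up to $X$ are values of $F$, so theorems on the set of all primes say nothing about them. Let $f$ be a newform with normalized Hecke eigenvalues $\lambda_f(n)$. We may ask:
\begin{enumerate}
\item does $\lambda_f(p)$ average to zero over the prime values of $F$?
\item do these primes split in a non-abelian extension as Chebotarev's theorem suggests?
\item are infinitely many of them represented by a given binary quadratic form?
\item is there a power saving in $\sum_{x,y\le N}\lambda_f(|F(x,y)|)$?
\end{enumerate}

\subsection{Previous results}
Question (3) is a question on congruences, answered by \eqref{eq:hbm}, when the quadratic form is alone in its genus. To our knowledge, (1)--(3) have been open beyond such abelian cases.

For quadratic polynomials in one variable, the analogue of (4) was studied by Blomer \cite{Bl} and by Templier and Tsimerman \cite{TT}. With the divisor function in place of $\lambda_f$, there are power savings for cubic forms (Greaves \cite{Gr}) and for $x^4+y^4$ (Leung and Pandey \cite{LP}). For cusp forms, the known bounds in (4) use absolute values and save a small power of $\log N$. For example, Woo \cite{Wo} obtains $N^2(\log N)^{-0.066}$ under a cuspidality hypothesis. Merikoski \cite{Me} has conjectured uniform square-root cancellation for certain dihedral forms, and has deduced from it an asymptotic formula for the primes $ax^2+by^3$.

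\subsection{Results}
Let $\Pi$ be a cuspidal automorphic representation of $\GL_2(\A_K)$ with unitary central character. We call $\Pi$ \emph{tempered} if its Satake parameters have absolute value $1$ outside a finite set $S$ of primes. We let $S$ contain the primes at which $\Pi$ or $K/\Q$ is ramified. Write $\sum\lambda(\fn)\Nm\fn^{-s}$ for $L(s,\Pi)$ with the factors at $S$ removed.

Fix $c\ge1$. A convex set $\cR\subset[-N,N]^2$ is \emph{admissible} if either
\begin{itemize}
\item[(a)] $\Area(\cR)\ge N^2/c$, or
\item[(b)] $\Area(\cR)\ge N^2(\log N)^{-c}$ and $|F|\ge N^3/c$ on $\cR$.
\end{itemize}
The squares in \eqref{eq:hbm} are admissible once $c$ is large enough. All $o$-terms below refer to $N\to\infty$ and are uniform in admissible $\cR$.

\begin{thm}\label{thm:main}
Let $\Pi$ be cuspidal and tempered. Then
\[\sum_{v\in\cP(\cR)}\lambda(\fn(v))=o\left(\frac{\Area(\cR)}{\log N}\right).\]
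\end{thm}

\begin{cor}\label{cor:new}
Let $f$ be a holomorphic newform of weight at least $2$, of any level and character. Then
\[\sum_{v\in\cP(\cR)}\lambda_f(|F(v)|)=o\left(\frac{\Area(\cR)}{\log N}\right).\]
\end{cor}

\begin{cor}\label{cor:cheb}
Let $E/K$ be a Galois extension whose group $G$ has only irreducible representations of degree at most $2$. Let $G'$ be the commutator subgroup and $\mathcal C$ a conjugacy class. Then
\begin{multline*}
\#\{v\in\cP(\cR):\Frob_{\fn(v)}\in\mathcal C\}\\
=\frac{|\mathcal C|}{|G'|}\,\#\{v\in\cP(\cR):\Frob_{\fn(v)}\in\mathcal CG'\}
+o\left(\frac{\Area(\cR)}{\log N}\right).
\end{multline*}
\end{cor}

The condition on the right is abelian. The hypothesis holds whenever $G$ has an abelian subgroup of index $2$.

\begin{cor}\label{cor:quad}
Let $Q$ be a primitive binary quadratic form of non-square discriminant $\Delta$, positive definite if $\Delta<0$. Assume that $\Disc(F)/\Delta$ is not a rational square. Then $F$ and $Q$ have infinitely many prime values in common if and only if some value of $F$ is prime to $2\Delta$ and congruent modulo $\Delta$ to a value of $Q$.
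\end{cor}

For instance, infinitely many primes are of both forms $x^3+2y^3$ and $u^2+23w^2$. The assumption on the discriminants cannot be dropped. Since $2$ is a cube modulo any prime $x^3+2y^3$, no such prime is represented by $4u^2+2uw+7w^2$.

\begin{thm}\label{thm:all}
Let $f$ be as in Corollary \ref{cor:new}. For $N_1,N_2\le N$ and $\epsilon>0$,
\[\sum_{1\le x\le N_1}\ \sum_{1\le y\le N_2}\lambda_f(|F(x,y)|)\ll_{f,F,\epsilon}N^{3/2+\epsilon}.\]
\end{thm}

\subsection{Guide to the text}
Section \ref{sec:pre} places the values of $F$ on the plane of trace zero in $K$ and collects some upper bounds. Section \ref{sec:lin} contains the new ingredient, a linear estimate of level $X^{7/20}$, where $X=N^3$.

Section \ref{sec:bil} gives a bilinear estimate. Its method, based on cross products and the large sieve, is Heath-Brown's \cite{HB}. Helfgott \cite{He1,He2} formulated it for general coefficients of Siegel--Walfisz type. He combined it with an identity of Vaughan's kind, and with an upper-bound sieve in the missing ranges, to show that $\mu(F(x,y))$ averages to zero. Section \ref{sec:pri} follows that plan, with a step taken from Harman's sieve \cite{Ha}. The corollaries and Theorem \ref{thm:all} are proved in Section \ref{sec:con}.

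\section{Notation and preliminaries}\label{sec:pre}

\subsection{Conventions}
We write $X=N^3$, $\cL=\log N$, $e(t)=e^{2\pi it}$ and $K_\infty=K\otimes\R$. The different of $K$ is $\fD$, the divisor function is $\tau$, and $\av$ denotes an average. The letter $C$ stands for a constant that may change from line to line. The exponents $H$ and $j$ in bounds are arbitrarily large, and $\epsilon>0$ is arbitrarily small. Implied constants may depend on these and on $F,\Pi,M,c$.

A function $h$ on the ideals of norm $\ll X$ is \emph{moderate} if $h(\fn)\ll(\tau(\fn)\cL)^C$. Let $\mu_\Pi$ be the inverse of $\lambda$ under convolution, and let $\Lambda_\Pi=\mu_\Pi*(\lambda\log\Nm)$. All three functions are moderate. Moreover, $\mu_\Pi(\fp)=-\lambda(\fp)$ and $\mu_\Pi(\fp^k)=0$ for $k\ge3$, while $\Lambda_\Pi$ is supported on prime powers and $\Lambda_\Pi(\fp)=\lambda(\fp)\log\Nm\fp$.

We order the prime ideals by norm, breaking ties arbitrarily. An ideal is \emph{rough} if all its prime factors have norm at least $z=X^{1/20}$. The \emph{content} of a vector in $\Z^3$ is the greatest common divisor of its coordinates. A vector of content $1$ is \emph{primitive}.

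\subsection{The plane of trace zero}
Choose $\delta\in K^*$ such that $\Tr\delta=\Tr\delta\theta=0$ and $\fd=\delta(1,\theta)$ is integral. The map $(x,y)\mapsto\nu=\delta(x-\theta y)$ identifies $\R^2$ with the plane $P\subset K_\infty$ of trace zero. It takes $\fn(x,y)$ to $\fn_\nu=\nu\fd^{-1}$. Let $L=\fd\cap P$. The image of $v_0+M\Z^2$ is a coset of a sublattice of $L$. Its characteristic function on $L$ is thus the restriction of a periodic function $\kappa:\fd\to\{0,1\}$.

A \emph{weight} is a smooth function $W$, supported in a fixed compact subset of $K_\infty^*$, whose derivatives of order $j\ge0$ are $O_j(\cL^{Cj})$. Given a weight, put
\begin{equation}
\cS(h)=\sum_{\nu\in L}\kappa(\nu)W(\nu/N)h(\fn_\nu).
\end{equation}

We separate the factors of $\fn_\nu$ as follows. Fix representatives $\fa$ of the ideal classes. Write each ideal $\fm$, once and for all, as $\alpha\fa^{-1}$, where $\alpha\in\fa$ has all its conjugates $\asymp(\Nm\fm)^{1/3}$ in absolute value. Restrict $\fm$ to one class and one dyadic range $\Nm\fm\asymp A^3$, and put
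\[B=N/A,\qquad \fb=\fd\fa^{-1}.\]
The $\nu\in L$ with $\fm\mid\fn_\nu$ are the products $\alpha\beta$ with $\beta\in\fb$ and $\Tr\alpha\beta=0$. For these, $\fn_\nu/\fm=\beta\fb^{-1}$. Expanding in Fourier series in $\beta$, we obtain
\begin{equation}\label{eq:sep}
\kappa(\alpha\beta)W\Big(\frac{\alpha\beta}N\Big)
=V\Big(\frac\beta B\Big)\sum_{\zeta,\xi}c_\alpha(\zeta,\xi)\,e\big(\Tr((\zeta+\xi/B)\beta)\big).
\end{equation}
Here $V\in C_c^\infty(K_\infty^*)$ is fixed, $\zeta$ runs over a fixed finite subset of $K$, and $\xi$ runs over a fixed lattice in $K_\infty$. Uniformly in $\alpha$, we have $c_\alpha(\zeta,\xi)\ll_j(1+|\xi|\cL^{-C})^{-j}$.

\subsection{Lattices}
A plane lattice of covolume $d$ that contains two independent vectors of length $O(Y)$ has $O(Y^2/d)$ vectors of length $O(Y)$. If $\alpha\in\Z^3$ is primitive, the lattice $\alpha^\perp\cap\Z^3$ has covolume $|\alpha|$.

\begin{lem}\label{lem:pairs}
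Consider pairs of non-zero vectors $\beta,\beta'\in\Z^3$ of length $O(B)$. There are $O(B^3)$ pairs with $\beta\times\beta'=0$. There are $O(B^6/Y)$ pairs for which $\beta\times\beta'$ is non-zero and has content at least $Y$.
\end{lem}
\begin{proof}
The first count is $\ll\sum_{0<|\beta_0|\ll B}(B/|\beta_0|)^2$. In the second case, both vectors are orthogonal to a primitive $\alpha$ with $|\alpha|\ll B^2/Y$. The count is then $\ll\sum_\alpha(B^2/|\alpha|)^2$.
\end{proof}

For an ideal $\fe$, let $L_\fe=\fd\fe\cap P$ and $\iota(\fe)=[L:L_\fe]$. Let $j(\fe)$ be the largest rational integer dividing $\fe$. We normalize area on $P$ so that $L$ has covolume $1$; this changes areas by a constant factor.

\begin{lem}\label{lem:level}
We have $\Nm\fe/j(\fe)\ll\iota(\fe)\le\Nm\fe$. If $\cR\subset P$ is convex and lies in $|\nu|\ll N$, then
\[\sum_{\Nm\fe\le D}\left|\#(L_\fe\cap\cR)-\frac{\Area(\cR)}{\iota(\fe)}\right|\ll D+ND^{1/2+\epsilon}.\]
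\end{lem}
\begin{proof}
The trace gives $\iota(\fe)=\Nm\fe/[\Tr\fd:\Tr\fd\fe]$. If $\Tr\fd\fe=n\Z$, then $n\mid\fd\fD\fe$, and so $n\ll j(\fe)$.

Each summand is $O(1+N/|\nu_\fe|)$, where $\nu_\fe$ is a shortest non-zero vector of $L_\fe$. We have $|\nu_\fe|\ll D^{1/2}$, and a given $\nu$ arises from at most $\tau(\fn_\nu)\ll D^\epsilon$ ideals $\fe$. Now sum $1/|\nu|$ over $\nu\in L$.
\end{proof}

\subsection{Upper bounds}
\begin{lem}\label{lem:div}
For $Y\ge1$, we have $\sum_{\nu\in L,\,0<|\nu|\le Y}\tau(\fn_\nu)^C\ll Y^2(\log2Y)^{C'}$, with $C'$ depending on $C$. The same holds with any fixed fractional ideal in place of $\fd$.
\end{lem}
\begin{proof}
An ideal $\fn$ has at most five prime factors of norm greater than $(\Nm\fn)^{1/6}$. The others can be grouped into at most seven products of norm at most $(\Nm\fn)^{1/3}$. Hence $\tau(\fn)\ll\tau(\fe)^7$ for some $\fe\mid\fn$ with $\Nm\fe\le(\Nm\fn)^{1/3}$. Apply Lemma \ref{lem:level} with $N=Y$ and $D\asymp Y$. The sum of $\tau(\fe)^{7C}j(\fe)/\Nm\fe$ over this range is bounded by a power of $\log2Y$.
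\end{proof}

\begin{lem}\label{lem:sieve}
Let $\cR$ be as in Lemma \ref{lem:level}. The number of $\nu\in L\cap\cR$ with $\fn_\nu$ rough is $\ll\Area(\cR)/\cL+N^{19/10}$.

Let $1/4\le u\le1/2$ and $0<\eta\le1/100$. The number of pairs $(\nu,\fm)$, with $\nu$ as before, $\fm\mid\fn_\nu$ and $X^u\le\Nm\fm\le X^{u+4\eta}$, is
\[\ll(\eta+\cL^{-1})\Area(\cR)/\cL+N^{19/10}.\]
The implied constant does not depend on $u$ or $\eta$.
\end{lem}
\begin{proof}
Fix a rough $\fm$ of norm at most $X^{0.54}$. Apply Selberg's sieve, with level $X^{1/100}$, to the integers $\Nm\fn_\nu$ for $\nu\in L_\fm\cap\cR$. We sift by the primes $p_0<p<X^{1/200}$, with $p_0$ a large constant. None of them divides the norm of a rough ideal.

For square-free $d$, inclusion and exclusion express the condition $d\mid\Nm\fn_\nu$ through conditions $\fe\mid\fn_\nu$ with $\fe\mid d$. The function $\iota$ is multiplicative on ideals of coprime norms. So the sifting density is multiplicative, and its value at $p$ is $n_p/p+O(p^{-2})$, where $n_p$ counts the primes of norm $p$. By the prime ideal theorem, the main term is $\ll\Area(\cR)/(\iota(\fm)\cL)$. Since $\Nm(\fe\fm)\le X^{0.57}$, Lemma \ref{lem:level} bounds the remainders, summed over all $\fm$, by $O(N^{19/10})$.

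Taking $\fm=(1)$ gives the first claim. For the second, we sum $j(\fm)/\Nm\fm$. Terms with $j(\fm)>1$ have $j(\fm)\ge z^{1/3}$ and contribute $O(\cL z^{-1/3})$. In the other terms, fix all but one of the $O(1)$ prime factors and use Mertens's estimate. This gives $O(\eta+\cL^{-1})$.
\end{proof}

\section{The linear sums}\label{sec:lin}

\subsection{Sketch}
In essence we must bound
\[\sum_{|\alpha|\asymp A}\Big|\sum_{|\beta|\asymp B,\ \Tr\alpha\beta=0}\lambda(\beta)\Big|,\]
for which the trivial bound is about $N^2$. Since cusp forms are bounded, each inner sum is $O(B^{3/2})$. This is enough precisely when $A^3$ lies below $X^{1/3}$. The bilinear estimate starts just above $X^{1/3}$. When the object is a sum over primes, even a narrow gap between such ranges can be fatal (compare \cite{FM}).

To make the ranges overlap, we detect $\Tr\alpha\beta=0$ by fractions $a/q$ with $q$ prime, in the spirit of Jutila's circle method \cite{Ju}. Automorphy then replaces $\beta$ by a shorter variable. The average over $a$ depends only on the incidence of a point and a line in $\mathbb P^2(\F_q)$. The spectral gap of that incidence relation gives a further saving on average over $\alpha$.

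\subsection{Additive twists}
Let $\psi$ be the standard character of $K\backslash\A_K$, with $\psi(x)=e(\Tr x)$ on $K_\infty$. Write
\[n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\qquad
w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.\]
The subscripts $\infty$, $\mathrm{fin}$ and $q$ denote the components at the infinite places, the finite places and the places over $q$. The next lemma is Wilton's bound \cite{Wi} over $K$. We use the Kirillov model as in \cite{BH}.

\begin{lem}\label{lem:wilton}
Let $V\in C_c^\infty(K_\infty^*)$. There is a smooth cusp form $\phi\in\Pi$ with the following property. For every fractional ideal $\fb$, every finite idele $t$ generating $\fb^{-1}$, and all $y\in K_\infty^*$ and $x\in\A_K$,
\begin{equation}\label{eq:wilton}
\sum_{0\ne\beta\in\fb}\lambda(\beta\fb^{-1})V(\beta y)\psi(\beta x)
=\frac{\phi(n(x)a(yt))}{(|\Nm y|\,\Nm\fb)^{1/2}}\ll(|\Nm y|\,\Nm\fb)^{-1/2}.
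\end{equation}
\end{lem}
\begin{proof}
At each place, the Kirillov model contains all smooth functions of compact support (\cite{JL}, \cite[\S3]{JS}). Take the vector $|\Nm y|^{1/2}V(y)$ at infinity, the characteristic function of the units at each prime of $S$, and the normalized spherical vector elsewhere. The equality is the Fourier expansion of the resulting form $\phi$. Smooth cusp forms with unitary central character are bounded, as are all their Lie derivatives.
\end{proof}

\subsection{Beyond the exponent $1/3$}
\begin{prop}\label{prop:lin}
For every weight $W$,
\[\sum_{\Nm\fm\le X^{7/20}}\Big|\sum_{\nu\in L_\fm}\kappa(\nu)W(\nu/N)\lambda(\fn_\nu/\fm)\Big|\ll N^{2-1/100}.\]
\end{prop}
\begin{proof}
Fix $\fa$ and $A\ll N^{7/20}$, and apply \eqref{eq:sep}. For given $\zeta$ and $\xi$, put
\[G(x)=\sum_{\beta\in\fb}\lambda(\beta\fb^{-1})V(\beta/B)\,e\big(\Tr((\zeta+\xi/B)\beta)\big)\psi(\beta x)\qquad(x\in\A_K).\]
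By \eqref{eq:wilton},
\[G(x)=B^{3/2}(\Nm\fb)^{-1/2}\phi_1\big(n(x)a(1/B)_\infty\big)\ll B^{3/2},\]
where $\phi_1$ is the right translate of $\phi$ by $n(\xi)_\infty\, n(-\zeta)_{\mathrm{fin}}\,a(t)$. For real $u$, write
\[G((u\alpha)_\infty)=\sum_h s_h(\alpha)e(hu).\]
Thus $s_h(\alpha)$ collects the terms with $\Tr\alpha\beta=h$. It vanishes unless $h\in\Z$ and $h\ll N$. Parseval's identity gives
\begin{equation}\label{eq:pars}
\sum_h|s_h(\alpha)|^2\ll B^3.
\end{equation}
By this and the decay of $c_\alpha$, we may discard $|\xi|>N^\epsilon$. It is then enough to show that
\begin{equation}\label{eq:goal}
\sum_\alpha|s_0(\alpha)|\ll N^{1.985+2\epsilon}.
\end{equation}

\emph{Step 1: prime moduli.} Let $R=N^{0.54}$. Let $q$ run over the primes in $(R,2R]$, and $a$ over $1,\dots,q-1$. The average $\av_q\av_a e(ah/q)$ equals $1$ for $h=0$. It is $O(\cL/R)$ for $0<|h|\ll N$, since at most one $q$ divides $h$. By \eqref{eq:pars} and Cauchy's inequality,
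\begin{equation}\label{eq:jut}
s_0(\alpha)=\av_q\av_a G((a\alpha/q)_\infty)+O(B^{3/2}N^{1/2}\cL/R).
\end{equation}
The errors add up to $\ll N^2A^{3/2}\cL/R\ll N^{1.985}\cL$. For each $\alpha$, only $O(1)$ primes $q$ divide $\Nm\alpha$, and their contribution is absorbed by the same error. Hence we may assume that $r=a\alpha$ is a unit at all places over $q$.

\emph{Step 2: automorphy.} The function $G$ is invariant under $K$. Since $\fa\fb$ is integral, it is also invariant under $\fa\otimes\Z_p$ for every $p$. Therefore $G((r/q)_\infty)=G((-r/q)_q)$.

Let $\gamma=\left(\begin{smallmatrix}0&-1/q\\q&0\end{smallmatrix}\right)\in\GL_2(\Q)$. We have
\[\gamma\,n\Big(-\frac rq\Big)=n\Big(\frac1{qr}\Big)\begin{pmatrix}-1/r&0\\q&-r\end{pmatrix},
\qquad \gamma\,a\Big(\frac1B\Big)=\frac qB\,a\Big(\frac B{q^2}\Big)w.\]
The form $\phi_1$ is left-invariant under $\gamma$. It is right-invariant under the principal congruence subgroup of some fixed level $M_1$, and $q\nmid M_1$ for large $N$. Use the first identity at $q$ and the second at infinity. This gives
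\begin{equation}\label{eq:dual}
G((r/q)_\infty)=\omega_q\,B^{3/2}(\Nm\fb)^{-1/2}\,\Psi\big((1/(qr))_q\big),
\end{equation}
where $|\omega_q|=1$ and
\[\Psi(x)=\phi_1\big(n(x)\,a(B/q^2)_\infty w_\infty\,k\big).\]
Here $k$ equals $\gamma$ at the finite places not over $q$, and $1$ elsewhere. Neither $\omega_q$ nor $\Psi$ depends on $r$.

Since $k\in\GL_2(\widehat\Z)$, the function $\Psi$ on $K\backslash\A_K$ is invariant under $M_1\OK\otimes\widehat\Z$. Thus
\[\Psi(x)=\sum_{\beta\in\fc}\widehat\Psi(\beta)\psi(\beta x),\qquad \fc=(M_1\fD)^{-1}.\]
Cuspidality gives $\widehat\Psi(0)=0$, and boundedness gives $\sum|\widehat\Psi(\beta)|^2\ll1$.

The Lie derivatives of $\phi_1$ of order $j$ are $O_j((1+|\xi|)^{2j})$. Hence the derivatives of $\Psi$ of order $j$ in $x_\infty$ are $O_j((N^{2\epsilon}R^2/B)^j)$. With an error $O(N^{-10})$ in $\Psi$, we may therefore restrict its expansion to
\[|\beta|\le B':=N^{3\epsilon}R^2/B\ll N^{0.43+3\epsilon}.\]
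Note that $1\le B'=o(q)$.

\emph{Step 3: incidence.} Identify $\fc/q\fc$ and $\fa/q\fa$ with $\OK/q$. This is a space of dimension $3$ over $\F_q$, on which the trace form is non-degenerate. For one-dimensional subspaces $\ell,\ell'$, let $I(\ell,\ell')$ be $1$ if they are orthogonal and $0$ otherwise. Let $u(\ell)$ be the sum of $\widehat\Psi(\beta)$ over the $\beta$ with $0<|\beta|\le B'$ that reduce into $\ell$. By \eqref{eq:dual},
\[\av_aG((a\alpha/q)_\infty)\ll B^{3/2}|T(\F_q\alpha^{-1})|+N^{-5},\]
where
\[T(\ell')=\sum_\ell u(\ell)\,\frac{qI(\ell,\ell')-1}{q-1}.\]

The $\beta$ in question are distinct and non-zero modulo $q$. On each $\ell$ some coordinate is injective, so $\ell$ contains $O(B')$ of them. Hence $\sum_\ell|u(\ell)|^2\ll B'$.

Let $J$ be the matrix with all entries $1$. Since $I$ is the incidence matrix of a projective plane, $II^{\mathsf T}=q\cdot\mathrm{Id}+J$. The matrix $(qI-J)/(q-1)$ thus has singular value $q^{3/2}/(q-1)$ on vectors of sum zero. It multiplies constant vectors by $-1/(q-1)$. Therefore
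\[\sum_{\ell'}|T(\ell')|^2\ll RB'.\]

Let $n_q$ be the number of pairs $\alpha,\alpha'$ that are proportional modulo $q$. Inversion preserves proportionality, so Cauchy's inequality gives
\[\sum_\alpha|T(\F_q\alpha^{-1})|\ll(n_qRB')^{1/2}.\]
In a basis of $\fa$, proportional pairs satisfy $q\mid\alpha\times\alpha'$. A non-zero cross product is divisible by $O(1)$ of the primes $q$. By Lemma \ref{lem:pairs},
\[\av_qn_q\ll A^3+\cL A^6/R^2\ll A^3.\]
The main terms in \eqref{eq:jut} thus add up to
\[\ll(B^3A^3RB')^{1/2}\ll N^{(3+0.54+0.43+3\epsilon)/2}.\]
This proves \eqref{eq:goal}.
\end{proof}

\section{The bilinear sums}\label{sec:bil}
In this section, implied constants may also depend on $\eta$.

\subsection{Orthogonal vectors}
For a function $b$ on $\Z^3$, write $\hat b(x)=\sum_\beta b(\beta)e(\beta\cdot x)$ and $\|b\|^2=\sum_\beta|b(\beta)|^2$.

\begin{prop}\label{prop:orth}
Let $\eta>0$, $N^{1/4}\le B\le N$ and $B^{1+\eta}\le A\le B^{2-\eta}$. Let $a$ and $b$ be supported on primitive vectors of length $\asymp A$ and $\asymp B$, respectively. Assume $\|a\|^2\ll A^3\cL^C$, $\|b\|^2\ll B^3\cL^C$ and $b\ll N^\epsilon$. Assume also that, for every $H$,
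\begin{equation}\label{eq:sw}
\hat b(r/q+\xi/B)\ll B^3\cL^{-H}\qquad(r\in\Z^3,\ q\le\cL^H,\ |\xi|\le\cL^H).
\end{equation}
Then $\sum_{\alpha\cdot\beta=0}a(\alpha)b(\beta)\ll(AB)^2\cL^{-H}$ for every $H$.
\end{prop}
\begin{proof}
Put $D=B^2/A$, so that $B^\eta\le D\le B^{1-\eta}$. Let $Z$ be an arbitrarily large fixed power of $\cL$. Choose an even $\omega\ge0$ in $C_c^\infty(\R^3\setminus\{0\})$ with $\omega(\alpha/A)=1$ on the support of $a$. By Cauchy's inequality, it is enough to prove
\begin{equation}\label{eq:var}
\sum_{\alpha\text{ primitive}}\omega(\alpha/A)\Big|\sum_{\beta\perp\alpha}b(\beta)\Big|^2\ll\frac{B^6\cL^C}{DZ}.
\end{equation}
Expand the square. Each triple $(\alpha,\beta,\beta')$ that occurs has $\beta\times\beta'=\pm g\alpha$, with $0\le g\ll D$.

Given $\beta$, there are $O(A^2/B)$ choices of $\alpha$. Given also $\alpha$ and $g$, there are $O(1)$ choices of $\beta'$, since $\beta\times\beta'$ determines $\beta'$ modulo $\Z\beta$. Using $2|b(\beta)b(\beta')|\le|b(\beta)|^2+|b(\beta')|^2$, we see that the terms with $g<D/Z$ contribute $\ll\|b\|^2(A^2/B)D/Z$. This is acceptable.

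By M\"obius inversion, the other terms add up to
\begin{equation}\label{eq:mob}
2\sum_{D/Z\le g\ll D}\ \sum_{d\ge1}\mu(d)\sum_{gd\mid\beta\times\beta'}b(\beta)\overline{b(\beta')}\,\omega\Big(\frac{\beta\times\beta'}{gA}\Big).
\end{equation}
By Lemma \ref{lem:pairs}, the terms with $d>B^{\eta/2}$ contribute $\ll N^\epsilon ZB^{6-\eta/2}/D$. We drop them, so that $m=gd\ll B^{1-\eta/2}$.

Expand the last factor in \eqref{eq:mob} in a Fourier series in $(\beta/B,\beta'/B)$. Its derivatives of order $j$ are $O_j(Z^j)$. So the coefficient at $(\xi,\xi')$ is $\ll(1+(|\xi|+|\xi'|)/Z)^{-20}$, uniformly in $g$. Write $b_\xi(\beta)=b(\beta)e(\xi\cdot\beta/B)$.

For primitive vectors, $m\mid\beta\times\beta'$ if and only if $\beta'\equiv t\beta\pmod m$ for a unit $t$, which is then unique. Hence
\[\sum_{m\mid\beta\times\beta'}b_\xi(\beta)\overline{b_{\xi'}(\beta')}
=\frac1{m^3}\sum_{t\in(\Z/m)^*}\ \sum_{r\in(\Z/m)^3}\hat b_\xi\Big(\frac{tr}m\Big)\overline{\hat b_{\xi'}\Big(\frac rm\Big)}.\]
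This is $\ll m^{-2}\sum_{q\mid m}(E_\xi(q)+E_{\xi'}(q))$, where $E_\xi(q)$ is the sum of $|\hat b_\xi|^2$ over the points of exact order $q$ in $\R^3/\Z^3$. Moreover,
\[\sum_{g\ge D/Z}\ \sum_{d:\,q\mid gd}(gd)^{-2}\ll\frac Z{qD}\sum_d\frac{(q,d)}{d^2}\ll\frac{Z\tau(q)}{qD}.\]
What remains of \eqref{eq:mob} is therefore
\begin{equation}\label{eq:rest}
\ll\frac ZD\sum_{\xi,\xi'}\Big(1+\frac{|\xi|+|\xi'|}Z\Big)^{-20}\sum_{q\ll B^{1-\eta/2}}\frac{\tau(q)}qE_\xi(q).
\end{equation}

We claim that, for $1\le Y\le B$,
\begin{equation}\label{eq:ls}
\sum_{Y\le q<2Y}E_\xi(q)\ll(Y^{2/3}+Y^2/B)\,B^3\|b\|^2.
\end{equation}
By the large sieve in three dimensions, it suffices to show that a cube of side $1/B$ contains $O(Y^{2/3}+Y^2/B)$ of the points involved. Let $r/q$ be one of them. One of its coordinates, say $r_1/q$, has reduced denominator $q_1\ge q^{1/3}$. If $r'/q'$ lies in the same cube, then $q'r_1/q$ is within $O(Y/B)$ of an integer. This leaves
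\[\ll(Y/q_1)(1+q_1Y/B)\ll Y^{2/3}+Y^2/B\]
values of $q'$, each with $O(1)$ values of $r'$. The claim follows.

The coefficients in \eqref{eq:rest} have sum $O(Z^6)$. By \eqref{eq:ls}, the terms with $q>Z^{40}$ or $|\xi|>Z^{40}$ contribute
\[\ll Z^7D^{-1}B^6\cL^C(Z^{-10}+B^{-\eta/4}).\]
The other terms are negligible by \eqref{eq:sw}. This proves \eqref{eq:var}.
\end{proof}

\subsection{Regular functions}
Call a moderate function $b$ \emph{regular} if, for every ideal $\fl$ and every prime $\fp$ greater than all primes dividing $\fl$,
\[b(\fp\fl)=\lambda(\fp)\,g_\fl(\Nm\fp),\]
where the function $g_\fl$ has supremum and total variation $\ll(\tau(\fl)\cL)^C$.

The functions $\lambda$, $\mu_\Pi$ and $\Lambda_\Pi$ are regular. Regularity is preserved by convolution, by multiplication by $\log\Nm$, and by restricting the norm to an interval. It is also preserved by restricting the norms of all prime factors to an interval.

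\begin{lem}\label{lem:sw}
Let $b$ be regular, $U$ a weight, and $\fb$ a fixed fractional ideal. For $N^{1/4}\le B\le N$, $q\le\cL^C$ and $\beta_0\in\fb$,
\[\sum_{\beta\in\beta_0+q\fb}b(\beta\fb^{-1})U(\beta/B)\ll B^3\cL^{-H}.\]
\end{lem}
\begin{proof}
For a unitary Hecke character $\chi$ of analytic conductor $C(\chi)$, the function $L(s,\Pi\otimes\chi)$ is entire. By \cite[Theorem 1.1]{HT}, there is $c_\epsilon>0$, independent of $\chi$, such that
\[|L(\sigma,\Pi\otimes\chi)|\ge c_\epsilon C(\chi)^{-\epsilon}\qquad\text{for }\sigma\ge1-c_\epsilon C(\chi)^{-\epsilon}.\]
This includes the twists by $\Nm^{it}$. The usual shift of contour gives
\begin{equation}\label{eq:pnt}
\sum_{\Nm\fp\le t}\lambda(\fp)\chi(\fp)\ll t(\log t)^{-H}\qquad\text{for }C(\chi)\le(\log t)^H.
\end{equation}

Let $y=\exp(\cL^{1/2})$. By Rankin's bound, the ideals of norm $\asymp B^3$ whose greatest prime factor is repeated, or has norm at most $y$, form a proportion $O(\cL^{-H})$ of all such ideals. By Cauchy's inequality we may discard them. Write the others as $\fp\fl$, with $\fp$ the greatest prime factor, and fix $\fl$.

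Write $\fl=\alpha\fa^{-1}$ as in Section \ref{sec:pre}, and $\beta=\alpha\pi$. Then $\fp=\pi\fc^{-1}$, where $\fc=\fb\fa^{-1}$. The congruence restricts $\pi$ modulo $q\fc$. Also $U(\beta/B)=U_1(\pi/Y)$, where $U_1$ is a weight and $Y^3=B^3/\Nm\fl\gg y$.

Apply Fourier inversion on the idele class group modulo $q$. It expresses the sum over $\pi$, as a function of $\fp$, as an integral of characters $\chi(\fp)$ against a measure of total mass $\cL^{O(1)}$. Up to an error $O(\cL^{-H})$, only characters with $C(\chi)\le\cL^{O(1)}$ occur. The condition that $\fp$ exceed the primes of $\fl$ is a condition on $\Nm\fp$, apart from $O(1)$ primes.

By \eqref{eq:pnt} and partial summation, the sum over $\fp$ is $\ll(\tau(\fl)\cL)^CY^3\cL^{-H}$ for every $H$. Now sum over $\fl$.
\end{proof}

\subsection{The bilinear estimate}
\begin{prop}\label{prop:bil}
Let $0<\eta\le1/100$. Let $a$ be moderate. Let $b$ be regular and supported on $X^{1/3+\eta}\le\Nm\fl\le X^{1/2-\eta}$. Then $\cS(a*b)\ll N^2\cL^{-H}$.
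\end{prop}
\begin{proof}
Apply \eqref{eq:sep}, with $\fm$ the argument of $a$. Only ranges with $N^{1/3+\eta}\ll B\ll N^{1/2-\eta}$ occur. For each $\zeta$ and $\xi$ we obtain a sum $\sum_{\Tr\alpha\beta=0}a_1(\alpha)b_1(\beta)$, where $a_1(\alpha)=a(\fm)c_\alpha(\zeta,\xi)$ and
\[b_1(\beta)=b(\beta\fb^{-1})V(\beta/B)\,e\big(\Tr((\zeta+\xi/B)\beta)\big).\]
By Lemma \ref{lem:div} and the decay of $c_\alpha$, we may assume $|\xi|\le\cL^C$.

Choose dual bases of $\fb$ and of its trace dual $(\fb\fD)^{-1}$, which contains $\fa$. Then $\Tr\alpha\beta$ becomes $\alpha\cdot\beta$. If $\alpha$ or $\beta$ has content $k$, then $\alpha\beta/k\in\fD^{-1}\cap P$. By Lemma \ref{lem:div}, contents greater than $Y$ contribute
\[\ll\cL^C\sum_{k>Y}\tau(k)^C(N/k)^2\ll N^2\cL^CY^{-1/2}.\]
Take $Y$ to be a large power of $\cL$.

For each $k,k'\le Y$, apply Proposition \ref{prop:orth} to $a_1(k\alpha)$ and $b_1(k'\beta)$, restricted to primitive vectors, with lengths $A/k$ and $B/k'$. The conditions on sizes hold. To check \eqref{eq:sw}, detect primitivity by $\sum_{d\mid\beta}\mu(d)$. The terms with $d>Y'$ contribute $\ll B^3\cL^C/Y'$, and we take $Y'$ to be a further large power of $\cL$. For $d\le Y'$, split the sum into residue classes and apply Lemma \ref{lem:sw}.
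\end{proof}

\section{The sum over primes}\label{sec:pri}
Fix $0<\eta\le1/100$ and put $U=X^{1/3+\eta}$. Then
\[U\le X^{7/20},\qquad Uz^2\le X^{1/2-\eta}.\]
Let $\lambda^\flat,\mu^\flat,\Lambda^\flat$ be the restrictions of $\lambda,\mu_\Pi,\Lambda_\Pi$ to rough ideals. Let $\mu^\sharp$ be the restriction of $\mu_\Pi$ to ideals all of whose prime factors have norm less than $z$. Thus $\lambda^\flat=\mu^\sharp*\lambda$. A subscript $\le$ or $>$ restricts a function to norms at most $U$ or greater than $U$.

\subsection{Small primes}
\begin{lem}\label{lem:har}
Let $h$ be regular and supported on rough ideals of norm at most $U$. Then $\cS(h*\lambda^\flat)\ll_\eta N^2\cL^{-H}$ for every weight.
\end{lem}
\begin{proof}
Put $h_1=h*\mu^\sharp$, so that $h*\lambda^\flat=h_1*\lambda$. Proposition \ref{prop:lin} bounds $\cS((h_1)_\le*\lambda)$.

An ideal in the support of $(h_1)_>$ has the form $\fm\fq_1^{k_1}\cdots\fq_s^{k_s}$. Here $\fm$ is rough, $\Nm\fm\le U$, the primes $\fq_1>\dots>\fq_s$ have norm less than $z$, and $k_i\le2$. Let $\fl$ be the first partial product $\fm\fq_1^{k_1}\cdots\fq_i^{k_i}$ of norm greater than $U$. Then $\Nm\fl\le Uz^2$. Summing over the remaining factors restricts $\lambda$ to ideals with no prime factor smaller than $\fq_i$.

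Let $i(\fl)$ be the position of the least prime factor of $\fl$ in our ordering. We have shown that
\[((h_1)_>*\lambda)(\fn)=\sum_{\fl\fl'=\fn,\ i(\fl')\ge i(\fl)}b(\fl)\lambda(\fl').\]
Here $b$ is the restriction of $h_1$ to those $\fl$ whose least prime factor $\fq$, with $\fq^k\,\|\,\fl$, satisfies $\Nm\fq<z$ and $U<\Nm\fl\le U\Nm\fq^k$.

Detect $i(\fl')\ge i(\fl)$ by
\[\int_0^1\Big(\sum_{0\le n\le CX}e(-nt)\Big)e\big(t\,i(\fl')-t\,i(\fl)\big)\,dt.\]
The kernel has $L^1$ norm $O(\cL)$. The function $b$ vanishes on primes, and multiplying an ideal $\fl\ne(1)$ by a greater prime changes neither $\fq$ nor $k$. Hence $b(\fl)e(-t\,i(\fl))$ is regular, uniformly in $t$. Apply Proposition \ref{prop:bil}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Suppose first that $\cR$ is of type (b), and view it as a subset of $P$. Choose a weight $0\le W\le1$ that equals $1$ on $\cR/N$ and is supported within distance $\cL^{-c-3}$ of it. The support of $W(\nu/N)$ in $P$ then lies in a convex set of area $\ll\Area(\cR)$. It contains $O(N^2\cL^{-c-3})$ lattice points outside $\cR$.

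Vaughan's identity, for the Euler product over primes of norm at least $z$, reads
\[\Lambda^\flat=\Lambda^\flat_\le+\mu^\flat_\le*(\lambda^\flat\log\Nm)-h_\le*\lambda^\flat-h_>*\lambda^\flat+(\mu^\flat_>*\lambda^\flat)*\Lambda^\flat_>,\]
where $h=\mu^\flat_\le*\Lambda^\flat_\le$. The first term contributes nothing to $\cS$. The second equals
\[(\log\Nm)\cdot(\mu^\flat_\le*\lambda^\flat)-(\mu^\flat_\le\log\Nm)*\lambda^\flat.\]
The factor $\cL^{-1}\log\Nm\fn_\nu$ can be absorbed into the weight. So Lemma \ref{lem:har} bounds the second and third terms by $O_\eta(N^2\cL^{-H})$.

Each of the last two terms is a sum over factorizations $\fn_\nu=\fm\fl$ into rough ideals. Both coefficients are regular, $\Nm\fm>U$, and $\Nm\fl\gg X/U^2$. Proposition \ref{prop:bil} disposes of the part with $\Nm\fm\le X^{1/2-\eta}$. It also disposes of the part with $U<\Nm\fl\le X^{1/2-\eta}$. These two parts are disjoint for large $N$. In what remains, $\Nm\fl$ lies in
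\[[X^{1/3-3\eta},X^{1/3+\eta}]\quad\text{or}\quad[X^{1/2-\eta},X^{1/2+3\eta}].\]
A rough ideal of norm $\ll X$ has $O(1)$ prime factors, so each factorization carries a coefficient $O(\cL)$. By Lemma \ref{lem:sieve},
\[\cS(\Lambda^\flat)=O\big((\eta+\cL^{-1})\Area(\cR)\big)+O_\eta(N^2\cL^{-H}).\]
The first constant does not depend on $\eta$. Since $\eta$ is arbitrary, $\cS(\Lambda^\flat)=o(\Area(\cR))$.

The points outside $\cR$ contribute $O(N^2\cL^{-c-2})$. The points for which $\Nm\fn_\nu$ is a proper power contribute $O(N^{3/2+\epsilon})$. Hence
\[\sum_{v\in\cP(\cR)}\lambda(\fn(v))\log|F(v)|=o(\Area(\cR)).\]
On $\cR$ we have $\log|F|=3\cL+O(1)$, and $\#\cP(\cR)\ll\Area(\cR)/\cL$ by Lemma \ref{lem:sieve}. This proves the theorem for type (b).

Now let $\cR$ be of type (a). Remove strips of width $\rho N$ about the real lines on which $F$ vanishes. By Lemma \ref{lem:sieve}, they contribute $O(\rho N^2/\cL+N^{19/10})$. The rest consists of $O(1)$ convex sets on which $|F|\gg\rho^3N^3$. Those of area less than $N^2\cL^{-2}$ are negligible, and the others are of type (b) for a suitable $c$. Let $\rho$ tend to $0$. \qed

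\section{Consequences and final remarks}\label{sec:con}

\subsection{Newforms}
Let $f$ have weight $k\ge2$, and let $\pi$ be its automorphic representation. By Langlands \cite{La} if $K/\Q$ is cyclic, and by Jacquet, Piatetski-Shapiro and Shalika \cite{JPSS} otherwise, $\pi$ has a base change $\Pi$ to $K$. At almost every prime of degree $d$ over $p$, the Satake parameters of $\Pi$ are the $d$th powers of those of $\pi_p$. So $\Pi$ is tempered, by Deligne's theorem, and $\lambda(\fp)=\lambda_f(p)$ for almost all $\fp$ of prime norm $p$.

If $\Pi$ were not cuspidal, its partial adjoint $L$-function would have a pole at $s=1$. That function equals $L(s,\Ad\pi)L(s,\Ad\pi\times\rho)$, up to finitely many factors, where $\zeta_K(s)=\zeta(s)L(s,\rho)$. By \cite{GJ}, $\Ad\pi$ is either cuspidal on $\GL_3$, or the sum of a quadratic character and a form of weight $2k-1\ge3$. The constituents of $\rho$ are either two cubic characters or one dihedral form with finite image. By Rankin--Selberg theory there is no pole. Hence $\Pi$ is cuspidal, and Corollary \ref{cor:new} follows from Theorem \ref{thm:main}.

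\begin{proof}[Proof of Theorem \ref{thm:all}]
Write $\lambda_f(\Nm\fn)=(h*\lambda)(\fn)$. The function $h$ is multiplicative on ideals of coprime norms and is $O((\Nm\fe)^\epsilon)$. It vanishes at almost all primes of degree one. Thus $h(\fe)=0$ unless $\Nm\fe$ is square-full outside a fixed finite set of primes. It follows that
\[\sum_{\Nm\fe\ll X}|h(\fe)|(\Nm\fe)^{-1/2}\ll N^\epsilon.\]

As a function on $\fd$, the characteristic function of
\[\{\delta(x-\theta y):x,y\in\Z,\ 1\le x\le N_1,\ 1\le y\le N_2\}\]
is an integral of additive characters against a measure of mass $O(\cL^2)$. The conjugates of the elements of this set are $\gg N^{-2}$ and $\ll N$. A smooth dyadic partition of unity on $K_\infty^*$ therefore covers the set by $O(\cL^3)$ dilates $V(y\,\cdot)$ of a single function, each with $|\Nm y|^{-1}\ll N^3$.

For each $\fe$, apply \eqref{eq:wilton} with $\fb=\fd\fe$. The sum of $\lambda(\fn_\nu/\fe)$ over the $\nu\in\fd\fe$ in the set is then $\ll\cL^5N^{3/2}(\Nm\fe)^{-1/2}$. Sum against $h(\fe)$.
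\end{proof}

\subsection{Frobenius classes and quadratic forms}
\begin{proof}[Proof of Corollary \ref{cor:cheb}]
Expand the characteristic function of $\mathcal C$ in irreducible characters. The linear characters contribute $|\mathcal C|/|G'|$ times the characteristic function of $\mathcal CG'$.

An irreducible representation of $G$ of degree $2$ has dihedral projective image, since $A_4$, $S_4$ and $A_5$ have irreducible representations of degree $3$. It is therefore induced from a subgroup of index $2$. By \cite[\S12]{JL}, it corresponds to a cuspidal representation of $\GL_2(\A_K)$, which is tempered. Apply Theorem \ref{thm:main} to each of these.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quad}]
The condition is plainly necessary. For the converse, let $\Gamma$ be the narrow class group of discriminant $\Delta$, and $E_0$ its ring class field. The group $G=\Gal(E_0/\Q)$ contains $\Gamma$ with index $2$ and acts on it by inversion, so $G'=\Gamma^2$. A prime $p\nmid2\Delta$ is represented by $Q$ if and only if $\Frob_p\in\mathcal C=\{[Q],[Q]^{-1}\}$. It is represented by the genus of $Q$ if and only if $\Frob_p\in\mathcal CG'$. By genus theory, the latter holds when $p$ is congruent modulo $\Delta$ to a value of $Q$.

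If $K$ were contained in $E_0$, its normal closure would have group $S_3$ and would contain $\Q(\sqrt\Delta)$. Then $\Disc(F)/\Delta$ would be a square. Hence $\Gal(E_0K/K)=G$, and a prime of norm $p$ has the same Frobenius class as $p$.

Let $F(v_0)$ be the given value, and take $M=2|\Delta|$. No prime divides all values of $F$ on $v_0+M\Z^2$, since $F$ has at most three zeros on $\mathbb P^1(\F_p)$. Apply \eqref{eq:hbm}, after the substitution $v\mapsto-v$ if $F(1,1)<0$. We obtain admissible squares on which $F>0$ and $\#\cP(\cR)\gg\Area(\cR)/\cL$. All the primes so obtained lie in the genus of $Q$. By Corollary \ref{cor:cheb}, a proportion $|\mathcal C|/|\Gamma^2|+o(1)$ of them are represented by $Q$.
\end{proof}

\subsection{What remains open}
Corollary \ref{cor:new} and Theorem \ref{thm:all} hold, with the same proofs, for any tempered newform whose base change to $K$ is cuspidal.

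We have not settled question (2) for groups with irreducible representations of degree $3$ or more. Nor have we proved the Sato--Tate law along the prime values of $F$ for forms without complex multiplication. Our method would need an analogue of Proposition \ref{prop:lin} for $\GL_n$, $n\ge3$. Finally, Theorem \ref{thm:all} is for fixed $f$ and $F$ and has exponent $3/2$, whereas Merikoski's conjecture asks for exponent $1$ with uniformity in both.

\end{document}
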